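\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}

\title{Peak boundary flux of Dirichlet eigenfunctions:\\ proof of the semidisk conjecture and sharp stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best constant in the inequality $|\partial_n u|\le C\lambda^{(d+2)/4}\|u\|_{L^2}$, where $u$ is a Dirichlet eigenfunction of the Laplacian with eigenvalue $\lambda$ on a bounded convex domain in $\R^d$. Equality holds only for the first eigenfunction of a half-ball, at the center of the flat face. The case of first eigenfunctions in the plane is the peak heat flux conjecture of Wang, Hoskins, Rachh, and Barnett. The proof is a calibration that writes the deficit in the inequality exactly, as a squared $L^2$ distance plus a nonnegative boundary term. It uses no rearrangement, and it also gives sharp bounds on the strength of singularities at conical points, including reentrant corners and crack tips. We deduce that, for first eigenfunctions, the deficit controls the Hausdorff distance to the nearest half-ball raised to the power $5+d/2$. This exponent is optimal in every dimension.
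\end{abstract}

\section{Introduction}\label{sec:intro}

When a body cools with its boundary held at zero temperature, the heat flux through the boundary eventually becomes proportional to the normal derivative of the first Dirichlet eigenfunction. It is natural to ask which shape, among those with a given decay rate, produces the largest flux at a single point. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded convex domain, and consider
\begin{equation}\label{eq:eig}
-\Delta u=\lambda u\ \text{ in }\Omega,\qquad u\in H^1_0(\Omega),\qquad \|u\|=1 .
\end{equation}
Throughout, $\|\cdot\|$ is the $L^2$ norm, and eigenfunctions are real and extended by zero to $\R^d$. Writing $(\lambda_1,u_1)$ for the first eigenpair, with $u_1\ge0$, the quantity to be maximized is the scale-invariant peak flux
\begin{equation}\label{eq:G}
\cG(\Omega):=\lambda_1^{-(d+2)/4}\,\sup_{\partial\Omega}|\partial_n u_1| .
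\end{equation}
(Lemma~\ref{lem:slope} shows that $|\partial_nu|$ is well defined at every boundary point.)

On the basis of numerical shape optimization, Wang, Hoskins, Rachh, and Barnett conjectured \cite[Conjecture~3]{WHRB} that in the plane $\cG$ is maximized by the semidisk, so that
\begin{equation}\label{eq:conj}
\cG(\Omega)\le\frac{1}{\sqrt\pi\,j_{1,1}\,|J_0(j_{1,1})|}\approx0.36558 .
\end{equation}
Here $j_{\nu,1}$ is the first positive zero of the Bessel function $J_\nu$. We prove \eqref{eq:conj}, extend it to all dimensions and all eigenfunctions, and find its optimal quantitative form.

\subsection{Sketch of the method}\label{sec:sketch}

Scale so that $\lambda=1$, and choose coordinates in which the boundary point of interest is the origin and $\Omega$ lies in the half-space $H=\{x_d>0\}$. The first step removes the unknown domain from the problem. Whatever $\Omega$ is, the function $w=|u|$ satisfies
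\begin{equation}\label{eq:relaxed}
w\in H^1_0(H),\qquad w\ge0,\qquad \mu:=(\Delta+1)w\ge0,
\end{equation}
where the measure $\mu$ is the absolute flux through $\partial\Omega$. We keep only these constraints, which define a convex set of functions.

The second step adds a divergence to the integrand $w^2$ so that it can be estimated pointwise. Let $U$ be the normalized first eigenfunction of the half-ball in $H$ that is centered at the origin and has first eigenvalue $1$. We construct an explicit function $\Psi\ge0$ that solves $(\Delta+1)\Psi=U$ in $H$, vanishes outside the half-ball, and has a dipole singularity at the origin. Then
\begin{equation}\label{eq:pointwise}
w^2+U^2+2\operatorname{div}(\Psi\nabla w-w\nabla\Psi)=(w-U)^2+2\Psi\mu\ge0 .
\end{equation}
On integration over $H$, the divergence contributes only at the singularity, where it produces a multiple of the slope of $w$. The result is
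\begin{equation}\label{eq:sketch}
1-\frac{|\partial_nu(0)|}{|\partial_nU(0)|}=\frac12\|w-U\|^2+\int_H\Psi\dd\mu .
\end{equation}
The sharp inequality and its equality case can be read off from \eqref{eq:sketch}. Stability requires estimating the right-hand side in terms of the geometry of $\Omega$.

\subsection{Related work}\label{sec:related}

The closest work is \cite{WHRB}. There \eqref{eq:conj} is proved with the constant $1.0868$ in place of $0.36558$, by combining a gradient bound for the torsion function with an $L^\infty$ estimate from \cite{vdB}. The semidisk is also shown to be a critical point under deformations of its arc. We know of no later improvement. Earlier estimates of the boundary behavior of eigenfunctions include the pointwise bounds of Payne and Stakgold \cite{PS} for convex domains and the $L^2(\partial\Omega)$ bounds of Hassell and Tao \cite{HT}. The analogous problem for the torsion function at fixed volume was studied in \cite{HS,vdBBN} and was recently solved in the plane \cite{Torsion}.

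Chiti \cite{Chiti} used symmetrization to prove sharp reverse H\"older inequalities for eigenfunctions, with balls as extremals. Weighted versions for domains in a convex planar wedge were given by Hasnaoui and Hermi \cite{HH}, building on the isoperimetric inequality of Payne and Weinberger \cite{PW}. In a half-plane the weight comes from regarding $u/x_2$ as a function on $\R^4$, a device used by Payne; see \cite{Payne}. This lifting can be combined with Chiti's inequality to give another route to \eqref{eq:conj}, a connection that seems to have gone unnoticed. We use the lifting only for part 3 of Theorem~\ref{th:sharp}. Our argument needs no isoperimetric inequality, so it applies to nonconvex cones, and it yields the exact deficit, which we estimate from both sides.

Two further ingredients have a long history. Adding a divergence and then bounding an integrand pointwise is the calibration method; a general formulation for constrained problems, with sums of squares as certificates, appears in \cite{CBFG}. Monotonicity of weighted spherical means of subharmonic functions is classical in Phragm\'en--Lindel\"of theory \cite{Ahlfors}, and we justify the integration of \eqref{eq:pointwise} by a Helmholtz version of it.

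\subsection{Contributions}

There are three main results. First, section~\ref{sec:calibration} proves the identity \eqref{eq:sketch} in a general cone. This gives the sharp bound on the leading coefficient of an eigenfunction at the vertex of a cone containing its domain, with no convexity assumption on either.

Second, section~\ref{sec:sharp} proves that every eigenfunction of every bounded convex domain satisfies $|\partial_nu|\le C_d\lambda^{(d+2)/4}$, where
\begin{equation}\label{eq:Cd}
C_d:=\frac{2^{1-d/2}}{\sqrt{\omega_d}\;\Gamma(\frac d2+1)\;j_{d/2,1}\;J_{d/2+1}(j_{d/2,1})}
\end{equation}
and $\omega_d$ is the volume of the unit ball. Half-balls are the only extremal domains. Since $J_2=-J_0$ at the zeros of $J_1$, the constant $C_2$ is the one in \eqref{eq:conj}.

Third, section~\ref{sec:stability} proves stability in Hausdorff distance with the optimal exponent $5+d/2$, which is $6$ in the plane. Explicit planar examples are given in section~\ref{sec:examples}.

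\section{A calibration in cones}\label{sec:calibration}

We write $x=r\theta$ with $r=|x|$. Let $\Sigma$ be a connected open subset of the unit sphere, and let $K=\{r\theta:r>0,\ \theta\in\Sigma\}$. We assume that the first Dirichlet eigenvalue of $\Sigma$ is positive and write it as $\gamma(\gamma+d-2)$ with $\gamma>0$. We also assume that the corresponding eigenfunction $Y>0$, normalized in $L^2(\Sigma)$, tends to zero at $\partial\Sigma$. Both assumptions hold for Lipschitz subdomains with nonempty boundary and, when $d=2$, for open arcs of any length up to and including $2\pi$. Set
\[
P(x):=r^\gamma Y(\theta),\qquad \nu:=\gamma+\tfrac d2-1,\qquad N:=2\nu+2=d+2\gamma>2 .
\]
The function $P$ is harmonic in $K$, and for radial $\chi$,
\begin{equation}\label{eq:sep}
\Delta(\chi P)=\Big(\chi''+\frac{N-1}{r}\chi'\Big)P .
\end{equation}

\subsection{The radial problem}

Let $R=j_{\nu,1}$ and $f(r)=\Gamma(\nu+1)(2/r)^\nu J_\nu(r)$. Then
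\[
(r^{N-1}f')'+r^{N-1}f=0,\qquad f(0)=1,
\]
and $f$ is positive on $[0,R)$ with a simple zero at $R$. For $r<R$ define
\begin{equation}\label{eq:psi}
I(r):=\int_r^Rf(s)^2s^{N-1}\dd s,\qquad
\psi(r):=f(r)\int_r^R\frac{I(s)}{s^{N-1}f(s)^2}\dd s,
\end{equation}
and let $\psi=0$ for $r\ge R$. The function $\psi$ is positive on $(0,R)$. It is comparable to $r^{2-N}$ as $r\searrow0$ and to $(R-r)^3$ as $r\nearrow R$. The formula $\int_0^RJ_\nu^2\,r\dd r=\frac12R^2J_{\nu+1}(R)^2$ gives
\begin{equation}\label{eq:S}
S_\nu:=I(0)^{-1/2}=\frac{\sqrt2}{2^\nu\,\Gamma(\nu+1)\,R\,J_{\nu+1}(R)} .
\end{equation}

\begin{lemma}\label{lem:radial}
Let $m\ge0$ be locally integrable on $(0,\infty)$ with $\int_0^1m^2r^{N-3}\dd r<\infty$. Suppose that the distribution $\sigma:=(r^{N-1}m')'+r^{N-1}m$ is a nonnegative measure on $(0,\infty)$. Then $m$ has a continuous representative with a finite limit $m(0+)$, and
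\begin{equation}\label{eq:radial}
\int_0^Rmf\,r^{N-1}\dd r=I(0)\,m(0+)+\int\psi\dd\sigma .
\end{equation}
\end{lemma}

\begin{proof}
The derivative of $r^{N-1}m'$ is a measure, so $m'$ has locally bounded variation and $m$ is locally Lipschitz. On $(0,R)$ put $v=m/f$ and
\[
q:=r^{N-1}f^2v'=r^{N-1}(fm'-f'm).
\]
Then $q'=f\sigma\ge0$, so $q$ has a limit in $[-\infty,\infty)$ at $0$. If this limit were nonzero, integrating $v'$ would give $|v|\ge cr^{2-N}$ for some $c>0$ and all small $r$. This contradicts the integrability assumption. Hence $q(0+)=0$, and
\[
q(r)=\int_{(0,r]}f\dd\sigma\ge0\qquad\text{for almost every }r\in(0,R).
\]
Thus $v$ is nonnegative and nondecreasing, and $m(0+)=v(0+)$ exists and is finite. Two applications of Tonelli's theorem give
\[
\int_0^Rvf^2r^{N-1}\dd r-I(0)v(0+)=\int_0^RIv'\dd r=\int_0^R\frac{I\,q}{r^{N-1}f^2}\dd r=\int\psi\dd\sigma .\qedhere
\]
\end{proof}

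\subsection{The deficit identity}

Define $U$ and $\Psi$ on $K\cap\{r<R\}$ by
\begin{equation}\label{eq:UPsi}
U:=S_\nu\,f(r)P,\qquad \Psi:=S_\nu\,\psi(r)P,
\end{equation}
and let both vanish elsewhere. Then $U$ is the normalized first eigenfunction of $K\cap\{r<R\}$, with eigenvalue $1$. The behavior of a function $w$ at the vertex is measured by
\begin{equation}\label{eq:kappa}
\kappa(w):=\lim_{r\searrow0}\,r^{-\gamma}\int_\Sigma w(r\theta)Y(\theta)\dd\theta .
\end{equation}
In particular, $\kappa(U)=S_\nu$.

\begin{theorem}\label{th:identity}
Let $w\in H^1_0(K)$ satisfy $w\ge0$ and $\|w\|=1$, and suppose that $\mu:=(\Delta+1)w$ is a nonnegative measure on $K$. Then the limit \eqref{eq:kappa} exists, and
\begin{equation}\label{eq:identity}
1-\frac{\kappa(w)}{S_\nu}=\frac12\|w-U\|^2+\int_K\Psi\dd\mu .
\end{equation}
\end{theorem}

\begin{proof}
Let $m(r)=r^{-\gamma}\int_\Sigma w(r\theta)Y(\theta)\dd\theta$. The Cauchy--Schwarz inequality and the Poincar\'e inequality on $\Sigma$ give
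\[
\int_0^\infty m^2r^{N-3}\dd r\le\int_K\frac{w^2}{r^2}\dd x\le\frac{\|\nabla w\|^2}{\gamma(\gamma+d-2)}<\infty .
\]
Fix a nonnegative $\chi\in C_c^\infty(0,\infty)$. The functions $\chi(r)r^\gamma(Y-\delta)_+$ are Lipschitz with compact support in $K$. As $\delta\searrow0$ they increase to $\chi P$ and converge to it in $H^1(K)$. Testing $\mu$ with them, we find
\[
\int_K\chi P\dd\mu=\int_K\big[w\chi P-\nabla w\cdot\nabla(\chi P)\big]\dd x=\int_Kw\,(\Delta+1)(\chi P)\dd x ,
\]
where the second equality follows by approximating $w$ with functions in $C_c^\infty(K)$. By \eqref{eq:sep}, the last integral is $\int_0^\infty m\,[(r^{N-1}\chi')'+r^{N-1}\chi]\dd r$. Therefore Lemma~\ref{lem:radial} applies, and $\sigma$ is the image of the measure $P\mu$ under $x\mapsto|x|$. Multiplying \eqref{eq:radial} by $S_\nu$ gives
\[
\int_KwU\dd x=\frac{\kappa(w)}{S_\nu}+\int_K\Psi\dd\mu .
\]
Since $\|w\|=\|U\|=1$, the left-hand side equals $1-\frac12\|w-U\|^2$.
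\end{proof}

\subsection{Application to eigenfunctions}

Let $u$ satisfy \eqref{eq:eig} on any bounded open set $\Omega$. We recall the form of Kato's inequality that is needed:
\begin{equation}\label{eq:kato}
(\Delta+\lambda)|u|\ge0\quad\text{as a distribution on }\R^d .
\end{equation}
To see this, let $u_\delta=(u^2+\delta^2)^{1/2}$ and $0\le\varphi\in C_c^\infty(\R^d)$, and test \eqref{eq:eig} with $\varphi u/u_\delta\in H^1_0(\Omega)$. Dropping the nonnegative term $\int\varphi\,\delta^2|\nabla u|^2u_\delta^{-3}$ leaves $-\int u_\delta\Delta\varphi\le\lambda\int\varphi|u|$. Letting $\delta\to0$ gives \eqref{eq:kato}.

If $\Omega\subset K$, Theorem~\ref{th:identity} therefore applies to $w(x)=\lambda^{-d/4}|u(x/\sqrt\lambda)|$. With
\[
U_\lambda(x)=\lambda^{d/4}U(\sqrt\lambda\,x),\qquad \Psi_\lambda(x)=\lambda^{d/4-1}\Psi(\sqrt\lambda\,x),\qquad \mu=(\Delta+\lambda)|u|,
\]
it reads
\begin{equation}\label{eq:scaled}
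1-\frac{\kappa(|u|)}{S_\nu\lambda^{(\nu+1)/2}}=\frac12\big\||u|-U_\lambda\big\|^2+\int_K\Psi_\lambda\dd\mu .
\end{equation}
Since $\kappa(U_\lambda)=S_\nu\lambda^{(\nu+1)/2}$, this proves the following.

\begin{corollary}\label{cor:cone}
Let $\Omega\subset K$ be bounded and open, and let $u$ satisfy \eqref{eq:eig}. Then $\kappa(|u|)\le S_\nu\lambda^{(\nu+1)/2}$. Equality holds if and only if $|u|$ is the first eigenfunction $U_\lambda$ of the sector $K\cap\{r<R/\sqrt\lambda\}$.
\end{corollary}

\section{Sharp bounds for convex domains}\label{sec:sharp}

In this section and the next, $K$ is the half-space $H=\{x_d>0\}$. Then
\[
\gamma=1,\qquad \nu=\tfrac d2,\qquad N=d+2,\qquad P=\sqrt{2/\omega_d}\;x_d,\qquad R=j_{d/2,1}>3 .
\]
The constant \eqref{eq:Cd} is $C_d=\sqrt{2/\omega_d}\,S_{d/2}$, and
\begin{equation}\label{eq:Uhalf}
U=C_d\,x_df(r),\qquad \Psi=C_d\,x_d\psi(r)\qquad\text{on }B_+:=H\cap\{r<R\}.
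\end{equation}

Let $\Omega$ be a bounded convex domain and let $u$ satisfy \eqref{eq:eig}. It is standard that $u$ is bounded. If $\Omega\subset\{0<x_d<L\}$, the maximum principle gives
\begin{equation}\label{eq:crude}
|u(x)|\le\tfrac12\lambda\|u\|_{L^\infty}\,x_d(L-x_d)\qquad\text{in }\Omega .
\end{equation}
Applying this at every supporting hyperplane bounds $|u|$ by a multiple of the distance to $\partial\Omega$. Interior gradient estimates then show that $u$ is Lipschitz on $\R^d$. The next lemma identifies $\kappa$ with the normal derivative. Expansions of this kind are well known for harmonic functions \cite[Lemma~11.17]{CS}.

\begin{lemma}\label{lem:slope}
Let $\Omega\subset H$ be a bounded convex domain with $0\in\partial\Omega$, and let $u$ satisfy \eqref{eq:eig}. Then $|u(x)|=a\,(x_d)_++o(|x|)$ as $x\to0$, where $a=\sqrt{2/\omega_d}\;\kappa(|u|)$.
\end{lemma}

\begin{proof}
We may take $\lambda=1$. The functions $w_t(x)=|u(tx)|/t$ are uniformly Lipschitz and vanish outside $H$. In $H$ they satisfy $\Delta w_t=\mu_t-t^2w_t$, where $\mu_t(E)=t^{1-d}\mu(tE)$. Near the origin $\Psi$ is comparable to $x_dr^{-d}$, and $\int_H\Psi\dd\mu$ is finite by \eqref{eq:identity}. Hence, for every compact $E\subset H$,
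\[
\mu_t(E)\le C_E\int_{tE}\Psi\dd\mu\to0\qquad\text{as }t\to0 .
\]
Every locally uniform subsequential limit of $w_t$ is therefore harmonic in $H$, Lipschitz, and zero outside $H$. By odd reflection and Liouville's theorem it equals $a(x_d)_+$ for some $a$. Passing to the limit in \eqref{eq:kappa} gives $\kappa(|u|)=a\sqrt{\omega_d/2}$, so the limit does not depend on the subsequence.
\end{proof}

We write $|\partial_nu(0)|$ for the number $a$. By rigid motions this defines $|\partial_nu|$ at every point of $\partial\Omega$. It agrees with the absolute value of the usual normal derivative wherever the latter exists, and it vanishes at points with more than one supporting hyperplane.

\begin{theorem}\label{th:sharp}
Let $\Omega\subset\R^d$ be a bounded convex domain, and let $u$ satisfy \eqref{eq:eig}. Then:
\begin{enumerate}
\item $|\partial_nu|\le C_d\,\lambda^{(d+2)/4}$ everywhere on $\partial\Omega$.
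\item The supremum of $|\partial_nu|$ equals $C_d\,\lambda^{(d+2)/4}$ if and only if $\Omega$ is a half-ball and $u=\pm u_1$. In that case it is attained only at the center of the flat face.
\item $|u(x)|\le C_d\,\lambda^{(d+2)/4}\dist(x,\partial\Omega)$ for all $x\in\Omega$.
\end{enumerate}
In particular $\cG(\Omega)\le C_d$, with equality exactly for half-balls, and \eqref{eq:conj} holds.
\end{theorem}

\begin{proof}
Scale so that $\lambda=1$. Given a boundary point, choose coordinates in which it is the origin and $\Omega\subset H$. By Lemma~\ref{lem:slope}, identity \eqref{eq:scaled} becomes
\begin{equation}\label{eq:main}
1-\frac{|\partial_nu(0)|}{C_d}=\frac12\big\||u|-U\big\|^2+\int_H\Psi\dd\mu .
\end{equation}
The right-hand side is nonnegative, which proves part 1.

For part 2, equation \eqref{eq:Uhalf} shows that the normal derivative of $U$ on the flat face of $B_+$ has modulus $C_df(r)$, which is continuous and equals $C_d$ at the center. Conversely, suppose $|\partial_nu(x_i)|\to C_d$ for some points $x_i\in\partial\Omega$. Pass to a subsequence along which the points and their supporting half-spaces converge, and choose coordinates in which the limits are $0$ and $H$. Applying \eqref{eq:main} at each $x_i$ and taking the limit gives $|u|=U$. The set $\{u\ne0\}$ is dense in $\Omega$ because $u$ is analytic there. Thus the open convex sets $\Omega$ and $B_+$ have the same closure, so they coincide, and $u=\pm U$. Taking a constant sequence shows that any point of equality is the center.

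For part 3 it suffices to prove $|u|\le C_dx_d$ whenever $\Omega\subset H$. Write $x=(x',x_d)$, and define
\[
W(x',z):=\frac{|u(x',|z|)|}{|z|},\qquad (x',z)\in\R^{d-1}\times\R^3=\R^{N}.
\]
This function is bounded by \eqref{eq:crude}, and $\int W^2=4\pi$. Let $\Phi\ge0$ be a test function supported in $\{z\ne0\}$. Its average over rotations of $z$ has the form $\varphi(x',|z|)/|z|$ with $0\le\varphi\in C_c^\infty(H)$. Since $\Delta(\varphi/|z|)=(\Delta\varphi)/|z|$, inequality \eqref{eq:kato} gives
\[
\int_{\R^N}W\,(\Delta+1)\Phi=4\pi\int_H|u|\,(\Delta+1)\varphi\ge0 .
\]
Cutting off a general test function in the region $|z|<\delta$ changes the left-hand side by $O(\delta)$. Hence $(\Delta+1)W\ge0$ on all of $\R^N$.

Fix $x\in\Omega$ and a point $(x',z)$ with $|z|=x_d$. Let $m(r)$ be the mean of $W$ over the sphere of radius $r$ about that point. Then $m$ is bounded, $m(0+)=|u(x)|/x_d$, and radial test functions show that $m$ satisfies the assumptions of Lemma~\ref{lem:radial}. The unit sphere in $\R^N$ has area $2\pi\omega_d$, so $\int_0^\infty m^2r^{N-1}\dd r\le2/\omega_d$. By \eqref{eq:radial} and the Cauchy--Schwarz inequality,
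\[
I(0)\,m(0+)\le\int_0^Rmf\,r^{N-1}\dd r\le\sqrt{2I(0)/\omega_d}.
\]
This says that $m(0+)\le C_d$.
\end{proof}

\section{Stability of half-balls}\label{sec:stability}

Let $\dist_{\mathcal H}$ denote the Hausdorff distance. We measure how far a convex domain is from a half-ball by the scale-invariant quantity
\[
\cA(\Omega):=\min\Big\{1,\ \sqrt{\lambda_1(\Omega)}\,\inf_B\dist_{\mathcal H}(\Omega,B)\Big\},
\]
where the infimum is over half-balls of all centers, radii, and orientations. In this section and in the appendix, $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line.

\begin{theorem}\label{th:stability}
In every dimension $d\ge2$:
\begin{enumerate}
\item Every bounded convex domain satisfies $C_d-\cG(\Omega)\ge c\,\cA(\Omega)^{5+d/2}$.
\item The exponent cannot be lowered. For all small $\rho>0$, the convex domains
\[
\Omega_\rho:=\{x\in B_+:\ x_1-x_d<R-\rho\}
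\]
satisfy $\cA(\Omega_\rho)\ge c\rho$ and $C_d-\cG(\Omega_\rho)\le C\rho^{5+d/2}$.
\end{enumerate}
\end{theorem}

The lower bound rests on the following estimate, which converts closeness of eigenfunctions into closeness of domains.

\begin{proposition}\label{prop:geometry}
Let $\Omega\subset H$ be a bounded convex domain with $0\in\partial\Omega$. Then its normalized first eigenfunction satisfies
\[
\|u_1-U\|^2\ge c\,\min\{1,\dist_{\mathcal H}(\Omega,B_+)\}^{5+d/2}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:geometry}]
We have $\dist_{\mathcal H}(\Omega,B_+)=\max\{\rho,\bar h\}$, where
\[
\rho:=\max_{z\in\overline{B_+}}\dist(z,\Omega)\le R,\qquad \bar h:=\max_{z\in\overline\Omega}\,(|z|-R)_+ .
\]
Because the zero of $f$ at $R$ is simple,
\begin{equation}\label{eq:Ulower}
U\ge c\,x_d(R^2-r^2)\qquad\text{on }B_+ .
\end{equation}

\emph{Step 1: the part of $B_+$ missed by $\Omega$.} We show that
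\begin{equation}\label{eq:inner}
\|u_1-U\|^2\ge c\rho^{5+d/2}.
\end{equation}
Assume $\rho>0$. Separating $\Omega$ from a point of $\overline{B_+}$ at distance $\rho$ gives a unit vector $e$ such that $x\cdot e\le z\cdot e-\rho$ on $\Omega$, where $z$ maximizes $x\cdot e$ over $\overline{B_+}$. Let $\Pi$ be a two-dimensional subspace containing $e$ and the coordinate vector $e_d$. Orthogonal projection onto $\Pi$ maps $\overline{B_+}$ into itself and preserves $x\cdot e$, so we may take $z\in\Pi$.

Let $\Delta_0\subset\Pi$ be the disk with center $\frac R2e_d$ and radius $\frac R4$. With $s=\rho/(4R)$, the disk $\Delta_1=(1-s)z+s\Delta_0$ has radius $\rho/16$, and its points satisfy
\[
x_d\ge\frac{\rho}{16},\qquad |x|\le R-\frac{\rho}{16},\qquad x\cdot e\ge z\cdot e-\frac\rho2 .
\]
Consider the set of points $x+\xi$ with $x\in\Delta_1$, $\xi\perp\Pi$, and $|\xi|^2\le R\rho/32$. It is disjoint from $\Omega$ and has volume $c\rho^{1+d/2}$. On it, $R^2-|x+\xi|^2\ge R\rho/32$, so $U\ge c\rho^2$ by \eqref{eq:Ulower}. Integrating $U^2$ over this set proves \eqref{eq:inner}.

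\emph{Step 2: a protrusion of $\Omega$ must be wide.} Let $h=\min\{\bar h,h_0\}$, where $h_0\in(0,\frac15)$ is a sufficiently small constant depending only on $d$. If $\rho\ge h$, the proposition follows from \eqref{eq:inner}. We may therefore assume $\rho<h$, and it remains to prove that $\|u_1-U\|^2\ge ch^{5+d/2}$.

If $x\notin\Omega$, moving $x$ a distance $h$ along the outer normal of a separating hyperplane gives a point at distance at least $h>\rho$ from $\Omega$. That point cannot lie in $\overline{B_+}$. It follows that
\begin{equation}\label{eq:core}
\{x:\ x_d>h,\ |x|<R-h\}\subset\Omega .
\end{equation}
Since $\overline\Omega$ is convex and contains $0$, it contains a point $(R+h)e$ with $|e|=1$. Put $s=e\cdot e_d\in[0,1]$ and
\[
y_0:=(R-7h)e+4\sqrt h\,(e_d-se),\qquad D_0:=\{x:\ |x-y_0|<\sqrt h,\ (x-y_0)\cdot e<0\}.
\]
The last coordinate of $y_0$ is $(R-7h)s+4\sqrt h(1-s^2)\ge4\sqrt h$, so $x_d>h$ on $D_0$. Splitting $x\in D_0$ into components parallel and orthogonal to $e$, and using $R>3$, gives
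\[
|x|^2\le(R-7h)^2+25h<(R-h)^2 .
\]
Thus $D_0\subset\Omega$ by \eqref{eq:core}. By convexity, $\Omega$ also contains
\[
D:=\tfrac1{16}D_0+\tfrac{15}{16}(R+h)e=\{x:\ |x-y|<4a,\ (x-y)\cdot e<0\},\qquad a:=\frac{\sqrt h}{64}.
\]
Here $y\cdot e=R+h/2$, and the component of $y$ orthogonal to $e$ has length at most $\sqrt h/4$.

\emph{Step 3: the eigenfunction on the protrusion.} We use a quantitative Hopf lemma: if $v\ge0$ is superharmonic in the ball $B(p,a)$, then
\begin{equation}\label{eq:hopf}
v(x)\ge c\,\Big(1-\frac{|x-p|}{a}\Big)\frac{1}{|B(p,a/4)|}\int_{B(p,a/4)}v\qquad\text{for }x\in B(p,a).
\end{equation}
For $|x-p|\le a/4$ this follows from the mean value inequality on $B(x,a/2)$. On the remaining annulus it follows by comparison with a radial harmonic function.

We may assume $\|u_1-U\|^2\le h^{3+d/2}$, since otherwise there is nothing to prove. The slab
\[
Z:=\{x:\ |x-y|<a,\ h/8<(y-x)\cdot e<h/4\}
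\]
has volume at least $ch^{(d+1)/2}$, and $U=0$ on $Z$ because $x\cdot e>R$ there. Given $x\in Z$, let $\hat x$ be its orthogonal projection onto the flat face of $D$, and set $p=\hat x-ae$. Then
\[
B(p,a)\subset D\subset\Omega,\qquad |x-p|\le a-h/8 .
\]
The inclusion implies $p_d\ge a$. Also $|p|^2\le(R+h/2-a)^2+h$, so $|p|\le R-a/2$ when $h_0$ is small. Hence $U\ge ch$ on $B(p,a/4)$ by \eqref{eq:Ulower}. The mean of $|u_1-U|$ over that ball is at most $Ch^{-d/4}\|u_1-U\|\le Ch^{3/2}$. For small $h_0$, the mean of $u_1$ is therefore at least $ch$.

Since $u_1$ is positive and superharmonic in $\Omega$, inequality \eqref{eq:hopf} gives $u_1(x)\ge ch^{3/2}$. This holds for every $x\in Z$, so
\[
\|u_1-U\|^2\ge\int_Zu_1^2\dd x\ge ch^{3+(d+1)/2}\ge ch^{5+d/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stability}]
Scale so that $\lambda_1=1$. At any boundary point, identity \eqref{eq:main} and Proposition~\ref{prop:geometry} give $C_d-|\partial_nu_1|\ge c\,\cA(\Omega)^{5+d/2}$. Taking the infimum over the boundary proves part 1.

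Part 2 is proved in Appendix~\ref{app:sharp} by bounding both terms on the right of \eqref{eq:scaled} from above. The exponent arises because $\Omega_\rho$ omits a sliver of volume about $\rho^{1+d/2}$ along the rim of $B_+$, where $U^2$ and $\Psi$ are both $O(\rho^4)$.
\end{proof}

\section{Explicit examples in the plane}\label{sec:examples}

\subsection{Convex domains}

For a rectangle with side ratio $\ell\ge1$, separation of variables gives $\cG=2\ell^{3/2}/[\pi(1+\ell^2)]$, which is largest at $\ell=\sqrt3$. Table~\ref{tab} compares this rectangle with three other shapes. Its peak flux is within one percent of the maximum although it is far from being a semidisk, which is consistent with the large exponent in Theorem~\ref{th:stability}.

\begin{table}[ht]
\centering
\caption{Peak flux of some planar convex domains. Decimal values are rounded.}\label{tab}
\medskip
\begin{tabular}{lccc}
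\toprule
Domain & $\cG$ & Value & $1-\cG/C_2$\\
\midrule
Disk & $1/(\sqrt\pi\,j_{0,1})$ & 0.2346 & 0.358\\
Square & $1/\pi$ & 0.3183 & 0.129\\
Rectangle, $\ell=\sqrt3$ & $3^{3/4}/(2\pi)$ & 0.3628 & 0.008\\
Semidisk & $C_2$ & 0.3656 & 0\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Reentrant corners and cracks}

As noted in \cite{WHRB}, the peak flux is infinite for a domain with a reentrant corner. Corollary~\ref{cor:cone} provides a sharp substitute. Suppose that a bounded open set $\Omega$ lies in the wedge $\{0<\theta<\beta\}$ with $\beta\le2\pi$, where $\theta$ now denotes the polar angle. Suppose also that a normalized eigenfunction has the usual corner expansion $u=k\,r^\nu\sin\nu\theta+o(r^\nu)$ with $\nu=\pi/\beta$. Then $\kappa(|u|)=|k|\sqrt{\beta/2}$, so
\[
|k|\le\frac{2^{1-\nu}\,\lambda^{(\nu+1)/2}}{\sqrt\beta\;\Gamma(\nu+1)\,j_{\nu,1}\,J_{\nu+1}(j_{\nu,1})},
\]
with equality for the first eigenfunction of a circular sector of angle $\beta$. The case $\beta=\pi$ gives the constant in \eqref{eq:conj}. At the tip of a straight crack, where $\beta=2\pi$, the bound is $|k|\le\sqrt2\,\lambda^{3/4}/\pi$, and the extremal domain is a disk slit along a radius.

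\section{Conclusions}\label{sec:conclusions}

We have shown that half-balls uniquely maximize the peak boundary flux of normalized Dirichlet eigenfunctions among convex domains, in every dimension. In the plane this confirms the conjecture of \cite{WHRB}. The shape optimization problem can be relaxed, with no loss, to a problem over nonnegative subsolutions in a fixed cone, and the relaxed problem has an explicit calibration. The resulting identity also gives the sharp bound at conical points and the optimal exponent for stability in Hausdorff distance.

Some related questions are not answered by these arguments. Theorem~\ref{th:sharp} bounds the gradient on the boundary and the quotient $|u|/\dist(\cdot,\partial\Omega)$ inside, but we do not know whether the same constant bounds $|\nabla u_1|$ throughout $\Omega$. The calibration is specific to the $L^2$ normalization, and other normalizations, such as fixing the total flux, may have different extremal shapes. Finally, the constant $C_d$ is attained only by first eigenfunctions, so the best constant for the $k$th eigenfunction with $k\ge2$ remains to be found.

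\appendix
\section{Proof of part 2 of Theorem~\ref{th:stability}}\label{app:sharp}

Let $(\lambda_k,u_k)$ be the eigenpairs of $\Omega_\rho$, with the $u_k$ orthonormal, and write $\lambda=\lambda_1$. Let $x''=(x_2,\dots,x_{d-1})$, which is absent when $d=2$. On the removed set
\[
E:=\overline{B_+}\cap\{x_1-x_d\ge R-\rho\}
\]
we have $x_1\ge R-\rho$, $x_d\le\rho$, and $|x''|^2\le2R\rho$. Choose a smooth function $\chi$ with $0\le\chi\le1$ that equals $1$ near $E$, is supported in
\[
\{|x_1-R|<2\rho,\ |x_d|<2\rho,\ |x''|^2<4R\rho\},
\]
and satisfies $|\nabla\chi|\le C\rho^{-1}$ and $|\Delta\chi|\le C\rho^{-2}$. Let $T$ be the intersection of this region with $B_+$. Both $x_d$ and $R-r$ are at most $2\rho$ on $T$, so
\begin{equation}\label{eq:T}
|T|\le C\rho^{1+d/2},\qquad U\le C\rho^2\ \text{ and }\ |\nabla U|\le C\rho\ \text{ on }T .
\end{equation}

\emph{The eigenvalue.} The function $V=(1-\chi)U$ belongs to $H^1_0(\Omega_\rho)$ and satisfies
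\[
(-\Delta-1)V=F:=2\nabla\chi\cdot\nabla U+U\Delta\chi\qquad\text{in }\Omega_\rho .
\]
By \eqref{eq:T}, $|F|\le C\mathbf 1_T$ and $\|V-U\|^2\le C\rho^{5+d/2}$. Domain monotonicity and the Rayleigh quotient of $V$ give
\begin{equation}\label{eq:lambda}
0\le\lambda-1\le\frac{\langle F,V\rangle}{\|V\|^2}\le C\rho^{3+d/2}.
\end{equation}

\emph{The $L^2$ term.} Let $\zeta\in H^1_0(\Omega_\rho)$ solve $-\Delta\zeta=F$. On the box $Q=(-R,R)^{d-1}\times(0,R)$, let $\eta,v\in H^1_0(Q)$ solve $-\Delta\eta=\mathbf 1_T$ and $-\Delta v=\eta$. The maximum principle gives $|\zeta|\le C\eta$.

Expansion in sine series shows that $\|\partial_{x_1}\partial_{x_d}v\|\le\|\Delta v\|=\|\eta\|$. Since $v$ vanishes on the faces $x_1=R$ and $x_d=0$, integrating the mixed derivative from these two faces gives $\|v\|_{L^2(T)}\le4\rho^2\|\eta\|$. Consequently
\[
\|\eta\|^2=\int_Tv\dd x\le4\rho^2|T|^{1/2}\|\eta\|,\qquad\text{and so}\qquad\|\zeta\|^2\le C\rho^{5+d/2}.
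\]
For every $k$ we have $(\lambda_k-1)\langle V,u_k\rangle=\langle F,u_k\rangle=\lambda_k\langle\zeta,u_k\rangle$. For $k\ge2$ we also have $\lambda_k\ge\lambda_2(B_+)>1$. The distance from $V$ to the span of $u_1$ is therefore at most $C\|\zeta\|$. Because $U$ and $u_1$ are unit vectors with nonnegative inner product,
\[
\|u_1-U\|\le\sqrt2\,\big(\|U-V\|+C\|\zeta\|\big).
\]
Finally, $\|U_\lambda-U\|\le C(\lambda-1)$ since $U$ is Lipschitz with compact support. Together with \eqref{eq:lambda}, these estimates give
\begin{equation}\label{eq:term1}
\|u_1-U_\lambda\|^2\le C\rho^{5+d/2}.
\end{equation}

\emph{The boundary term.} The nonnegative measure $\mu=(\Delta+\lambda)u_1$ on $\R^d$ is supported on $\partial\Omega_\rho$. Since $\lambda\ge1$, the function $\Psi_\lambda$ vanishes on the sphere $r=R$, so only $E$ contributes to $\int_H\Psi_\lambda\dd\mu$. The cubic vanishing of $\psi$ at $R$ gives
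\[
\Psi_\lambda\le Cx_d(R-r)^3\le C\rho^4\qquad\text{on }E .
\]
By part 3 of Theorem~\ref{th:sharp}, $-\Delta u_1=\lambda u_1\le Cx_d$ in $\Omega_\rho$. Since $-\Delta[x_d(R^2-r^2)]=(2d+4)x_d$, the maximum principle gives $u_1\le Cx_d(R^2-r^2)$. In particular $u_1\le C\rho^2$ on $T$, and
\[
\mu(E)\le\int\chi\dd\mu=\int u_1(\Delta+\lambda)\chi\dd x\le C|T| .
\]
Hence $\int_H\Psi_\lambda\dd\mu\le C\rho^{5+d/2}$. Inserting this bound and \eqref{eq:term1} into \eqref{eq:scaled}, and using Lemma~\ref{lem:slope} at the origin, we obtain $C_d-\cG(\Omega_\rho)\le C\rho^{5+d/2}$.

\emph{The distance to half-balls.} Suppose that $\cA(\Omega_\rho)=o(\rho)$ along some sequence $\rho\to0$. Then there are half-balls $B'$, with centers $b$, radii $R'$, and flat faces of inner normal $e'$, such that $\dist_{\mathcal H}(\Omega_\rho,B')=o(\rho)$. These half-balls converge to $B_+$, so $e'\to e_d$. The support functions of $\Omega_\rho$ and $B'$ differ by $o(\rho)$, uniformly on the unit sphere.

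For unit vectors $\theta$ in a fixed small neighborhood of $e_d$, the two support functions are $R$ and $b\cdot\theta+R'$. It follows that $|b|+|R'-R|=o(\rho)$. At $\theta=-e_d$ they are $0$ and $-b_d+R'\sin\alpha$, where $\alpha$ is the angle between $e'$ and $e_d$. Thus $\alpha=o(\rho)$ as well. We conclude that $\dist_{\mathcal H}(B',B_+)=o(\rho)$, and hence $\dist_{\mathcal H}(\Omega_\rho,B_+)=o(\rho)$. This is impossible, because the point $Re_1\in\overline{B_+}$ is at distance at least $\rho/\sqrt2$ from $\Omega_\rho$. Therefore $\cA(\Omega_\rho)\ge c\rho$ for all small $\rho$. \qed

\end{document}
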